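\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\DN}{\mathrm{DN}}
\newcommand{\p}{\partial}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\let\phi=\varphi
\let\epsilon=\varepsilon

\title[Multiplicity of optimal Dirichlet eigenvalues]{Multiplicity of optimal
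Dirichlet eigenvalues via the Dirichlet-to-Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The first open problem in Henrot's book on extremal eigenvalues is to prove that
$\lambda_{k-1}=\lambda_k$ for a domain that minimizes the $k$th Dirichlet
eigenvalue at fixed volume. We prove this, for every $k\geq2$ and in every
dimension $d\geq2$, for all smooth local minimizers and for all global minimizers
without inward cusps, in particular Lipschitz ones. With no regularity hypothesis,
we show that every minimizer has the property after the removal of a null set.
Whether minimizers can have cusps is not decided here. The proof identifies the
shape Hessian with a Dirichlet-to-Neumann map, taken at the eigenvalue itself, and
finds an unstable direction whenever $\lambda_{k-1}<\lambda_k$.
\end{abstract}

\maketitle

\section{Introduction}

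Let $\Omega\subset\bbR^d$, $d\geq2$, be a bounded open set, with Dirichlet
eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ and real orthonormal eigenfunctions
$\phi_1,\phi_2,\ldots$. Minimizing $\lambda_k$ at fixed volume is the same as
minimizing the scale invariant quantity
\[
  \cF_k(\Omega)=|\Omega|^{2/d}\lambda_k(\Omega).
\]
We call $\Omega$ a \emph{local minimizer} if, for the flow $\Phi_t$ of each vector
field $X\in C_c^\infty(\bbR^d;\bbR^d)$, the function
$t\mapsto\cF_k(\Phi_t(\Omega))$ has a local minimum at $t=0$. For smooth domains
our result reads as follows.

\begin{theorem}\label{thm:smooth}
Let $k\geq2$. If $\Omega$ has smooth boundary and is a local minimizer of $\cF_k$,
then
\begin{equation}\label{eq:mult}
  \lambda_{k-1}(\Omega)=\lambda_k(\Omega).
\end{equation}
\end{theorem}

To prove \eqref{eq:mult} for minimizers is Open Problem~1 in \cite{Hen}. It holds
for $k=2$, since by the Krahn--Szeg\H{o} inequality the minimizer is a pair of
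equal balls. For larger $k$ it is supported by the computations in \cite{AF,Oud}.
A first variation argument shows that a regular minimizer cannot have
$\lambda_{k-1}<\lambda_k=\lambda_{k+1}$; see \cite[Section~2.5]{Hen}. The
difficulty is therefore to exclude a simple eigenvalue.

In that case the eigenfunction $u=\phi_k$ satisfies the overdetermined condition
$|\p_\nu u|=\text{const}$ on $\p\Omega$. This is not contradictory, as the radial
eigenfunctions of a ball show, and $u$ changes sign, so the moving plane method
does not apply. Berger \cite{Ber} ruled out the higher radial eigenfunctions of the
disk by an explicit second order expansion. To our knowledge, \eqref{eq:mult} has
not been proved for any $k\geq3$, even assuming that the minimizer is smooth.

Our approach comes from the work of Berkolaiko, Cox, Helffer and Sundqvist
\cite{BCHS} on nodal deficiency. They construct a Dirichlet-to-Neumann map
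\emph{at} a Dirichlet eigenvalue, by restricting to solvable boundary data and
projecting the normal derivative, and they express its Morse index by counting
eigenvalues. Their map is the Hessian of the energy of a spectral partition
\cite{BCCM,BCCKM}. We use the one-sided version (see also \cite{AM}). If
$\lambda=\lambda_k$ is simple, let
\begin{equation}\label{eq:S}
  S=\Big\{f\in L^2(\p\Omega):\int_{\p\Omega}f\,\p_\nu u=0\Big\}.
\end{equation}
Each smooth $f\in S$ is the trace of a unique solution $v^f$ of
$-\Delta v=\lambda v$ that is orthogonal to $u$, and we set
\begin{equation}\label{eq:DN}
  \DN f=\Pi_S(\p_\nu v^f),
\end{equation}
with $\Pi_S$ the orthogonal projection onto $S$. Local minimality implies
$\DN+H\geq0$ on $S$, where $H$ is the mean curvature. We show that this, together
with its extension to variations that change the volume, is impossible for
$k\geq2$. The solutions of the overdetermined problem do not have to be classified.

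We next turn to global minimizers. These exist in the class of quasi-open sets of
finite measure \cite{Buc,MP}, and they are bounded \cite{Buc}. By a
\emph{minimizer} we always mean one in this class. Minimizers are not known to be
smooth, but only one type of singularity matters for us.

\begin{definition}\label{def:cusp}
A point $x\in\bbR^d$ is a \emph{cusp} of $\Omega$ if $|B_r(x)\setminus\Omega|$ is
positive for every $r>0$, but is $o(r^d)$ as $r\to0$.
\end{definition}

A Lipschitz domain has no cusps, nor does any open set with an exterior cone at
each boundary point. We can now state our main theorem.

\begin{theorem}\label{thm:main}
Let $k\geq2$, and let $\Omega\subset\bbR^d$ be a minimizer of $\cF_k$.
\begin{enumerate}
\item If $\Omega$ has no cusps, then $\lambda_{k-1}(\Omega)=\lambda_k(\Omega)$.
\item In all cases there is a minimizer $\omega\subset\Omega$ with
$|\Omega\setminus\omega|=0$ and $\lambda_{k-1}(\omega)=\lambda_k(\omega)$.
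\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:scope}
By (2), for all $k\geq2$ and $d\geq2$ the minimum is attained at a multiple
eigenvalue. This is much softer than (1), since $\omega$ is obtained by cutting
$\Omega$ along a nodal set. We do not prove \eqref{eq:mult} for an unmodified
minimizer with cusps. Such points are not excluded by the regularity theory in
\cite{KL}, and our test functions need not belong to $H^1$ near them.
\end{remark}

\begin{remark}
Several ingredients have a history. The sum rules in Section~\ref{sec:high} are
those behind universal eigenvalue inequalities \cite{HS,PPW}. Summing a stability
inequality over the components of a vector field is a standard device for minimal
surfaces; see \cite{Ros}. Lemma~\ref{lem:lower} uses the counting argument of
Friedlander and Filonov \cite{Fil,Fri}, and the vector fields in
Lemma~\ref{lem:upper} are those of Rohleder \cite{Roh}. The reduction to a free
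boundary problem in Section~\ref{sec:global} is in the spirit of \cite{BMPV,MTV}.
\end{remark}

\subsection*{Outline}
Section~\ref{sec:prelim} introduces domains with a small singular set and derives
the first order optimality conditions. Section~\ref{sec:hessian} treats the second
variation. We prove instability for $d\geq3$ in Section~\ref{sec:high}, and for
$d=2$, by a different argument, in Section~\ref{sec:plane}. This yields
Theorem~\ref{thm:smooth}. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:global}, and Section~\ref{sec:disk} compares the argument with an
explicit calculation on the disk.

\section{Preliminary analysis}\label{sec:prelim}

\subsection{Almost smooth domains}

\begin{definition}\label{def:almost}
A bounded open set $\Omega$ is \emph{almost smooth} if there is a compact set
$\Sigma\subset\p\Omega$, with $\mathcal H^{d-2}(\Sigma)=0$, such that near each
point of $\Gamma:=\p\Omega\setminus\Sigma$ the set $\Omega$ is the region on one
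side of a smooth hypersurface.
\end{definition}

When $d=2$ this means that $\p\Omega$ is smooth. In general $\Sigma$ has zero
capacity, so there are smooth functions $\eta_m$ with
\begin{equation}\label{eq:cutoff}
  0\leq\eta_m\leq1,\qquad \eta_m=0\text{ near }\Sigma,\qquad
  \|1-\eta_m\|_{H^1(\bbR^d)}\to0.
\end{equation}
Sections~\ref{sec:prelim}--\ref{sec:plane} are devoted to the following statement,
which contains Theorem~\ref{thm:smooth}.

\begin{proposition}\label{prop:almost}
Let $k\geq2$. If $\Omega$ is an almost smooth local minimizer of $\cF_k$, and
$\nabla\phi_{k-1}$ is bounded, then $\lambda_{k-1}=\lambda_k$.
\end{proposition}

We argue by contradiction. \emph{Until the end of Section~\ref{sec:plane}, we
assume that $\Omega$ satisfies these hypotheses and that
$\lambda_{k-1}<\lambda_k$.} We write
\begin{equation}\label{eq:notation}
  \lambda=\lambda_k,\qquad \mu=\lambda_{k-1},\qquad \delta=\lambda-\mu,\qquad
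  c=\frac{2\lambda}{d|\Omega|},\qquad E=\spn\{\phi_1,\ldots,\phi_{k-1}\}.
\end{equation}
On $\Gamma$, let $\nu$ be the outward unit normal and $H=\dv_\Gamma\nu$, so that
$H=d-1$ for the unit ball. For a function $v$ that is smooth up to $\Gamma$,
\begin{equation}\label{eq:split}
  \Delta v=\nabla^2v(\nu,\nu)+H\,\p_\nu v+\Delta_\Gamma v\quad\text{on }\Gamma.
\end{equation}
It follows that every Dirichlet eigenfunction $\phi$ satisfies
\begin{equation}\label{eq:robin}
  \tfrac12\p_\nu|\nabla\phi|^2+H|\nabla\phi|^2=0\quad\text{on }\Gamma.
\end{equation}

\subsection{The first variation}

\begin{lemma}\label{lem:first}
The eigenvalue $\lambda$ is simple, and $u=\phi_k$ satisfies
\begin{equation}\label{eq:first}
  (\p_\nu u)^2=c\ \text{ on }\Gamma,\qquad
  \int_\Omega(e\cdot\nabla u)^2=\frac\lambda d\ \text{ for every unit vector }e.
\end{equation}
Moreover, $\Omega$ is connected.
\end{lemma}

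\begin{proof}
Let $u$ be any normalized eigenfunction for $\lambda$, and let $\Phi_t$ be the flow
of $X$. The maximum $\ell(t)$ of the Rayleigh quotient over
$\{v\circ\Phi_t^{-1}:v\in E\oplus\bbR u\}$ is an upper bound for
$\lambda_k(\Phi_t(\Omega))$, with equality at $t=0$. It is the top eigenvalue of a
smooth $k\times k$ matrix pencil, and is simple at $t=0$ because $\mu<\lambda$.
Thus $|\Phi_t(\Omega)|^{2/d}\ell(t)$ is smooth near $0$ and has a local minimum
there. Setting its derivative equal to zero gives
\[
  \int_\Omega\big(|\nabla u|^2-\lambda u^2+c\big)\dv X-2\,\nabla u\cdot(DX)\nabla u=0.
\]
If $X=(x\cdot e)e$ near $\overline\Omega$, this is the second identity in
\eqref{eq:first}. If $X$ vanishes near $\Sigma$, an integration by parts turns it
into $\int_\Gamma(c-(\p_\nu u)^2)\,X\cdot\nu=0$, which gives the first.

Each component of $\Omega$ has boundary points in $\Gamma$, since $\Sigma$ does not
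separate $\bbR^d$. If $\lambda$ were multiple, some normalized eigenfunction would
have $\p_\nu u=0$ at a given point of $\Gamma$, contrary to \eqref{eq:first}. So
$\lambda$ is simple. By \eqref{eq:first}, $u$ is nontrivial on each component of
$\Omega$, and hence there is only one.
\end{proof}

\section{The Hessian and the Dirichlet-to-Neumann map}\label{sec:hessian}

Let $\cW$ be the space of functions $w=w_0|_\Omega+\psi$, with
$w_0\in C_c^\infty(\bbR^d\setminus\Sigma)$ and $\psi\in H^1_0(\Omega)$. Their
traces on $\Gamma$ are the functions in $C_c^\infty(\Gamma)$, and those with zero
trace belong to $H^1_0(\Omega)$. On $\cW$ we define the forms
\[
  q(v,w)=\int_\Omega\nabla v\cdot\nabla w-\lambda vw,\qquad
  q_H(v,w)=q(v,w)+\int_\Gamma Hvw,
\]
writing $q(w)=q(w,w)$ and $q_H(w)=q_H(w,w)$. With $\ip\cdot\cdot$ denoting the
$L^2$ inner product, we let
\begin{equation}\label{eq:W0}
  \cW_0=\big\{w\in\cW:\ip wu=0,\ q(w,\phi_i)=0\text{ for }i<k\big\}.
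\end{equation}
Note that $\cW_0$ is defined by $k$ linear conditions.

\begin{proposition}\label{prop:stable}
Every $f\in C_c^\infty(\Gamma)$ is the trace of an element of $\cW_0$, and
\begin{equation}\label{eq:stable}
  q_H(w)\geq\frac{d+2}{4\lambda}\,q(w,u)^2\qquad\text{for all }w\in\cW_0.
\end{equation}
\end{proposition}

For smooth $\Omega$ and $f\in S$ we have $v^f\in\cW_0$ and $q(v^f)=\ip{\DN f}f$,
so \eqref{eq:stable} includes the inequality $\DN+H\geq0$ from the introduction.

\begin{proof}
We use Hadamard's variational formulas; see \cite[Chapter~5]{HP}. Given $f$, choose
a smooth field $X$, compactly supported away from $\Sigma$, with
$X\cdot\nu=-f/\p_\nu u$ on $\Gamma$. Let $\Omega_t=\Phi_t(\Omega)$ have volume
$V(t)$, and $k$th eigenvalue $\lambda(t)$ with normalized eigenfunction $u_t$.
Since $\lambda$ is simple, $\lambda(t)$ and $u_t\circ\Phi_t\in H^1_0(\Omega)$ are
smooth in $t$, and the latter is jointly smooth up to $\Gamma$ by elliptic
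regularity. Primes will denote $t$-derivatives at $0$.

The function $u'=(u_t\circ\Phi_t)'-X\cdot\nabla u$ lies in $\cW$, and satisfies
\begin{equation}\label{eq:uprime}
  -\Delta u'-\lambda u'=\lambda'u,\qquad u'|_\Gamma=f,\qquad \ip{u'}u=0.
\end{equation}
Thus $q(u',\psi)=\lambda'\ip u\psi$ for $\psi\in H^1_0(\Omega)$, and so
$u'\in\cW_0$. Hadamard's formula gives
\[
  \frac{d}{dt}\big(\lambda(t)+cV(t)\big)
  =\int_{\Phi_t(\Gamma)}\big(c-|\nabla u_t|^2\big)X\cdot\nu,
  \qquad \lambda'=\int_\Gamma f\,\p_\nu u=q(u',u).
\]
The factor $c-|\nabla u_t|^2$ vanishes on $\Gamma$ at $t=0$, so only this factor
needs to be differentiated. Using \eqref{eq:robin}, and then \eqref{eq:uprime}, we
obtain
\[
  \lambda''+cV''
  =-\int_\Gamma\big(2\,\p_\nu u\,\p_\nu u'-2cH\,X\cdot\nu\big)X\cdot\nu
  =2\int_\Gamma\big(f\,\p_\nu u'+Hf^2\big)=2q_H(u').
\]
Since $V'/V=-d\lambda'/(2\lambda)$, local minimality implies
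\[
  0\leq\lambda\big(\log\cF_k(\Omega_t)\big)''
  =\lambda''+cV''-\frac{d+2}{2\lambda}(\lambda')^2,
\]
which is \eqref{eq:stable} for $w=u'$.

Any other $w\in\cW_0$ with trace $f$ equals $u'+\psi$, where
$\psi\in H^1_0(\Omega)$ is orthogonal to $E$ and to $u$. Then
$q_H(w)=q_H(u')+q(\psi)\geq q_H(u')$, while $q(w,u)=q(u',u)$.
\end{proof}

It is useful to have a version without constraints.

\begin{corollary}\label{cor:stable}
For every $v\in\cW$ and $n\geq k$,
\begin{equation}\label{eq:stable2}
  q_H(v)+\sum_{i\leq n,\ i\neq k}\frac{q(v,\phi_i)^2}{\lambda-\lambda_i}
  -2\ip vu\,q(v,u)\geq\frac{d+2}{4\lambda}\,q(v,u)^2.
\end{equation}
\end{corollary}

\begin{proof}
The function
\[
  w=v+\sum_{i\leq n,\ i\neq k}\frac{q(v,\phi_i)}{\lambda-\lambda_i}\,\phi_i-\ip vu\,u
\]
belongs to $\cW_0$. It has $q(w,u)=q(v,u)$, and $q_H(w)$ is the left-hand side of
\eqref{eq:stable2}.
\end{proof}

\section{Sum rules: proof of Proposition~\ref{prop:almost} for $d\geq3$}
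\label{sec:high}

We test the Hessian with the partial derivatives of $\phi:=\phi_{k-1}$. The unknown
curvature will cancel in the sum over coordinates, leaving an inequality between
the numbers
\[
  T_i=\sum_{j=1}^d\ip{\p_j\phi}{\phi_i}^2,\qquad i\geq1.
\]

\begin{lemma}\label{lem:sums}
We have $T_i=0$ whenever $\lambda_i=\mu$, and
\begin{equation}\label{eq:sums}
  \sum_iT_i=\mu,\qquad
  \sum_{\lambda_i\neq\mu}\frac{T_i}{\lambda_i-\mu}=\frac d4,\qquad
  T_k\leq\frac\lambda d.
\end{equation}
\end{lemma}

\begin{proof}
The first sum is $\|\nabla\phi\|^2$, by Parseval's identity. The function
$x_j\phi\in H^1_0(\Omega)$ satisfies $(-\Delta-\mu)(x_j\phi)=-2\p_j\phi$, so
\[
  (\lambda_i-\mu)\ip{x_j\phi}{\phi_i}=-2\ip{\p_j\phi}{\phi_i}.
\]
Hence $T_i=0$ if $\lambda_i=\mu$, and the second sum equals
$-\frac12\sum_j\ip{x_j\phi}{\p_j\phi}=d/4$. Finally, $T_k$ is the squared length of
the vector $\int_\Omega\phi\nabla u$. Thus $T_k=\ip\phi{e\cdot\nabla u}^2$ for some
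unit vector $e$, and \eqref{eq:first} gives $T_k\leq\lambda/d$.
\end{proof}

Let $I=\{i:i\neq k,\ \lambda_i\neq\mu\}$. No eigenvalue lies strictly between $\mu$
and $\lambda$, and therefore
\[
  r_i:=\frac{\lambda_i-\mu}{\lambda_i-\lambda}>0\qquad\text{for all }i\in I.
\]
We also put $s=\delta/\lambda$.

\begin{lemma}\label{lem:test}
We have
\begin{equation}\label{eq:test}
  \sum_{i\in I}r_iT_i\leq\Big(1-\frac{d+2}4s\Big)T_k.
\end{equation}
\end{lemma}

\begin{proof}
Each $v_j=\p_j\phi$ is a bounded solution of $-\Delta v_j=\mu v_j$, smooth up to
$\Gamma$. With $\eta_m$ as in \eqref{eq:cutoff} we have $\eta_mv_j\in\cW$. When we
integrate by parts in $\sum_jq_H(\eta_mv_j)$, the boundary terms cancel by
\eqref{eq:robin}, and so
\begin{equation}\label{eq:lim1}
  \sum_jq_H(\eta_mv_j)
  =\int_\Omega\big(|\nabla\eta_m|^2-\delta\eta_m^2\big)|\nabla\phi|^2
  \longrightarrow-\delta\mu.
\end{equation}
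For $\psi\in C_c^\infty(\Omega)$ the equation for $v_j$ gives
\begin{gather*}
  \int_\Omega|\nabla(v_j\psi)|^2=\int_\Omega v_j^2\big(|\nabla\psi|^2+\mu\psi^2\big),\\
  q(\eta_mv_j,\psi)=-\delta\ip{\eta_mv_j}\psi
  +\int_\Omega\nabla\eta_m\cdot\big(v_j\nabla\psi-\psi\nabla v_j\big).
\end{gather*}
The first identity implies $\|\psi\nabla v_j\|\leq C\|\psi\|_{H^1}$. The second
therefore extends to $\psi\in H^1_0(\Omega)$, and yields
\begin{equation}\label{eq:lim2}
  q(\eta_mv_j,\phi_i)\longrightarrow-\delta\ip{v_j}{\phi_i}\qquad\text{for each }i.
\end{equation}

We now apply \eqref{eq:stable2} to $\eta_mv_j$ and sum over $j$. Letting
$m\to\infty$, and then $n\to\infty$, we find from \eqref{eq:lim1} and
\eqref{eq:lim2} that
\[
  -\delta\mu+\sum_{i\in I}\frac{\delta^2T_i}{\lambda-\lambda_i}+2\delta T_k
  \geq\frac{d+2}{4\lambda}\,\delta^2T_k.
\]
To get \eqref{eq:test}, divide by $\delta$, substitute $\mu=T_k+\sum_{i\in I}T_i$,
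and note that $1-\delta/(\lambda-\lambda_i)=r_i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:almost} for $d\geq3$]
By Lemma~\ref{lem:sums},
\[
  \sum_{i\in I}\frac{T_i}{r_i}
  =\sum_{\lambda_i\neq\mu}T_i\Big(1-\frac\delta{\lambda_i-\mu}\Big)
  =\mu-\frac{d\delta}4=\lambda\Big(1-\frac{d+4}4s\Big),
\]
where the term $i=k$ in the second sum is zero. The left-hand side is nonnegative,
so $s\leq4/(d+4)\leq4/7$. The Cauchy--Schwarz inequality, Lemma~\ref{lem:test} and
the bound $T_k\leq\lambda/d$ now give
\[
  (\mu-T_k)^2=\Big(\sum_{i\in I}T_i\Big)^2
  \leq\lambda T_k\Big(1-\frac{d+2}4s\Big)\Big(1-\frac{d+4}4s\Big)
  \leq\frac{\lambda^2}d\Big(1-\frac{d+3}4s\Big)^2.
\]
Since $\mu-T_k\geq\lambda(1-s-1/d)$, taking square roots leads to
\[
  1-\frac1d-\frac1{\sqrt d}\leq s\Big(1-\frac{d+3}{4\sqrt d}\Big)
  \leq\frac47\Big(1-\frac{\sqrt3}2\Big)<0.077.
\]
For $d\geq3$ the left-hand side is at least $\frac23-\frac1{\sqrt3}>0.089$, a
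contradiction.
\end{proof}

\section{An index count: proof of Proposition~\ref{prop:almost} for $d=2$}
\label{sec:plane}

In the plane the preceding estimate is too weak. We instead derive two incompatible
bounds for the number $N$ of Neumann eigenvalues of $\Omega$ in $[0,\lambda]$,
counted with multiplicity.

Now $\Gamma=\p\Omega$ is a finite union of smooth closed curves, and primes denote
derivatives with respect to arclength. Let $K$ be the space of solutions to
\begin{equation}\label{eq:K}
  -\Delta\chi=\lambda\chi\ \text{ in }\Omega,\qquad
  \p_\nu\chi=0\ \text{ and }\ \chi''+\lambda\chi=0\ \text{ on }\Gamma.
\end{equation}
This space may be trivial; its role is to account for a case of equality.

\subsection{The lower bound}
The main step is a comparison of $\DN$ with the differential operator
$Af=-2f''-\lambda f$ on $\Gamma$. By \eqref{eq:first}, $\p_\nu u$ is locally
constant, so $A$ maps smooth functions in $S$ into $S$.

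\begin{lemma}\label{lem:anti}
For every smooth $f\in S$ we have $\ip{\DN f}{Af}\geq0$.
\end{lemma}

\begin{proof}
Let $v=v^f$ and $h=\p_\nu v$. Each $\p_jv$ solves $-\Delta w=\lambda w$, so it is
$q$-orthogonal to $H^1_0(\Omega)$, and \eqref{eq:stable2} reduces to
$q_H(\p_jv)\geq0$. If $\tau$ is the unit tangent, then by \eqref{eq:split} and the
relation $\nu'=H\tau$,
\[
  \nabla^2v(\nu,\nu)=-\lambda f-Hh-f'',\qquad \nabla^2v(\nu,\tau)=h'-Hf'.
\]
Green's formula therefore gives
\begin{align*}
  0\leq\sum_{j=1}^2q_H(\p_jv)
  &=\int_\Gamma h\,\nabla^2v(\nu,\nu)+f'\,\nabla^2v(\nu,\tau)+H\big(h^2+(f')^2\big)\\
  &=\int_\Gamma\big(-\lambda fh-f''h+f'h'\big)=\int_\Gamma h\,Af.
\end{align*}
Since $Af\in S$, we can replace $h$ by $\Pi_Sh=\DN f$.
\end{proof}

\begin{lemma}\label{lem:lower}
The form of $\DN$ is nonpositive on a four-dimensional subspace of $S$, and
\[
  N\geq k+4+\dim K.
\]
\end{lemma}

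\begin{proof}
Let $L$ be the length of the outer component of $\Gamma$. Since $k\geq2$, the
isoperimetric and Krahn--Szeg\H{o} inequalities imply
\begin{equation}\label{eq:length}
  \lambda L^2\geq4\pi\lambda_2|\Omega|\geq8\pi^2j_{0,1}^2>32\pi^2,
\end{equation}
where $j_{0,1}>2$ is the first positive zero of the Bessel function $J_0$. Let $Y$
be spanned by $\cos(2\pi nt/L)$ and $\sin(2\pi nt/L)$, $n=1,2$, where $t$ is
arclength on the outer component and the functions are set to zero on the other
components. Then $Y\subset S$ and $AY\subset Y$. The eigenvalues of $A$ on $Y$ are
$8\pi^2n^2/L^2-\lambda$, and these are negative by \eqref{eq:length}.

Let $f\in Y$ be an eigenvector of the symmetric operator $\Pi_Y\DN|_Y$, with
eigenvalue $\sigma$. As $Af\in Y$, Lemma~\ref{lem:anti} gives
$\sigma\ip f{Af}\geq0$, so $\sigma\leq0$. Hence $q(v^f)=\ip{\DN f}f\leq0$ for all
$f\in Y$.

Now consider the subspace
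\[
  (E\oplus\bbR u)+\{v^f:f\in Y\}+K
\]
of $H^1(\Omega)$. The three summands are mutually $q$-orthogonal, and $q\leq0$ on
each. The trace of $\chi\in K$ satisfies $A\chi=\lambda\chi$, so it is orthogonal
to $Y$, and by unique continuation it vanishes only if $\chi=0$. The sum is
therefore direct, of dimension $k+4+\dim K$. The min-max principle completes the
proof.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have $N\leq k+2+\dim K$.
\end{lemma}

\begin{proof}
Let $E_N$ be the span of the Neumann eigenfunctions with eigenvalue in
$(0,\lambda]$, which has dimension $N-1$. For $(\phi,\chi)\in E\times E_N$ define
\[
  V=\nabla\phi+(-\p_2\chi,\p_1\chi).
\]
This vector field is normal to $\Gamma$. With $\Gamma$ positively oriented,
Stokes' theorem gives
\[
  \int_\Omega(\dv V)^2+(\curl V)^2-|DV|^2=2\int_\Omega\det DV
  =\int_\Gamma\big(V_1V_2'-V_2V_1'\big)=\int_\Gamma H|V|^2.
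\]
The two terms in the definition of $V$ are orthogonal in $L^2(\Omega)$, and so
\begin{equation}\label{eq:hodge}
  q_H(V_1)+q_H(V_2)
  =\big(\|\Delta\phi\|^2-\lambda\|\nabla\phi\|^2\big)
  +\big(\|\Delta\chi\|^2-\lambda\|\nabla\chi\|^2\big)\leq0.
\end{equation}
Equality requires $\phi=0$ and $-\Delta\chi=\lambda\chi$.

The pairs $(\phi,\chi)$ for which $V_1,V_2\in\cW_0$ form a space of dimension at
least
\[
  (k-1)+(N-1)-2k=N-k-2.
\]
It suffices to show that each such pair lies in $\{0\}\times K$. By
Proposition~\ref{prop:stable} we have equality in \eqref{eq:hodge}, with
$q_H(V_1)=q_H(V_2)=0$. Thus $\phi=0$ and $-\Delta V_j=\lambda V_j$. Since $q_H$ is
nonnegative on $\cW_0$, the Cauchy--Schwarz inequality gives
\[
  0=q_H(V_j,w)=\int_\Gamma(\p_\nu V_j+HV_j)\,w\qquad\text{for all }w\in\cW_0.
\]
The trace of $w$ is an arbitrary smooth function, so
$\p_\nu\nabla\chi+H\nabla\chi=0$ on $\Gamma$. The normal component of this equation
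is $\nabla^2\chi(\nu,\nu)=0$, which by \eqref{eq:split} means
$\chi''+\lambda\chi=0$. Hence $\chi\in K$.
\end{proof}

Lemmas~\ref{lem:lower} and~\ref{lem:upper} contradict each other. This finishes the
proof of Proposition~\ref{prop:almost}, and with it that of
Theorem~\ref{thm:smooth}.

\section{Global minimizers: proof of Theorem~\ref{thm:main}}\label{sec:global}

In this section $\Omega$ is a quasi-open minimizer with $\lambda_{k-1}<\lambda_k$;
otherwise there is nothing to prove. We keep the notation \eqref{eq:notation} and
write $u=\phi_k$. Recall that $H^1_0(\Omega)$ consists of the functions in
$H^1(\bbR^d)$ that vanish quasi-everywhere outside $\Omega$, and that the
eigenfunctions are bounded. The integral defining $q$ is now taken over $\bbR^d$.
By scaling and the choice of $c$, the set $\Omega$ also minimizes
$\lambda_k+c|\cdot|$ among quasi-open sets.

We will use the following observation twice. For a ball $B=B_r(x)$ with $r<1$, let
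$\zeta_B$ be the function that equals $0$ on $B$, equals $1$ outside
$B_{\sqrt r}(x)$, and is affine in $\log|\cdot-x|$ in between. Then, for any
bounded $v\in H^1(\bbR^d)$,
\begin{equation}\label{eq:log}
  \|\zeta_Bv-v\|_{H^1}\to0\quad\text{as }r\to0,\text{ uniformly in }x.
\end{equation}

\subsection{Reduction to a free boundary problem}
Define
\[
  J_B(v)=\int_B|\nabla v|^2+c\,\big|B\cap\{v\neq0\}\big|.
\]

\begin{lemma}\label{lem:almostmin}
The sets $\Omega$ and $\{u\neq0\}$ agree almost everywhere. Moreover, there are
constants $C,r_0>0$ such that
\begin{equation}\label{eq:almostmin}
  J_B(u)\leq(1+Cr)J_B(v)
\end{equation}
for every ball $B$ of radius $r\leq r_0$ and every $v\in u+H^1_0(B)$.
\end{lemma}

\begin{proof}
We can assume $J_B(v)\leq J:=J_B(u)$. Note that $J\to0$ as $r\to0$, uniformly in
the center of $B$. The function $\psi=v-u$ has $|\{\psi\neq0\}|\leq2J/c$, and
$\|\psi\|\leq Cr\sqrt J$ by Poincar\'e's inequality. Since $u$ is bounded,
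$\|v\|^2=1+O(rJ)$. Using $q(u)=0$, we get
\begin{equation}\label{eq:theta}
  \theta:=\frac{q(v)}{\|v\|^2}=\int_B\big(|\nabla v|^2-|\nabla u|^2\big)+O(rJ)=O(J).
\end{equation}

Let $\Omega'=(\Omega\setminus\overline B)\cup\{v\neq0\}$, so that $H^1_0(\Omega')$
contains $v$ and $\zeta_BE$. If $r_0$ is small, \eqref{eq:log} shows that
$\zeta_BE$ has dimension $k-1$, and that $q(e)\leq-\frac\delta2\|e\|^2$ for
$e\in\zeta_BE$. Such an $e$ belongs to $H^1_0(\Omega)$ and vanishes on $B$, so
\[
  q(v,e)=q(u,e)=0,\qquad |\ip ve|=|\ip ue|\leq Cr\|e\|,
\]
where we used $u\perp E$ and $|B_{\sqrt r}|\leq Cr$. Put $\sigma=\theta+r|\theta|$.
For $t\in\bbR$ we then have
\[
  \sigma\|tv+e\|^2-q(tv+e)
  \geq r|\theta|\,t^2\|v\|^2-Cr|\theta|\,|t|\,\|e\|+\tfrac\delta4\|e\|^2\geq0,
\]
provided $r_0$ is small. Thus $\lambda_k(\Omega')\leq\lambda+\sigma$, and the
minimality of $\Omega$ gives
\[
  c\,|B\cap\Omega|\leq c\,\big|B\cap\{v\neq0\}\big|+\theta+r|\theta|.
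\]
Taking $v=u$ proves the first claim. For general $v$ we use \eqref{eq:theta} to
obtain $J\leq J_B(v)+CrJ$, and \eqref{eq:almostmin} follows.
\end{proof}

In the terminology of \cite{DT}, $u$ is an almost minimizer of the two-phase
Bernoulli functional. We use the following known consequences of
\eqref{eq:almostmin}.

\begin{enumerate}[(R1)]
\item The function $u$ is locally Lipschitz, and its blow-up limits at free
boundary points minimize $J_B$ on every ball. Each phase is nondegenerate: if
$x\in\p\{\pm u>0\}$, then $\liminf_{r\to0}r^{-1}\sup_{B_r(x)}u^\pm>0$. See
\cite[Sections~8--10]{DT}.
\item In a ball where $u\geq0$, the set $\{u>0\}$ is locally one side of a
$C^{1,\alpha}$ hypersurface, except at a closed set of boundary points of Hausdorff
dimension at most $d-5$, which is empty for $d\leq4$. See \cite{DET,DS}.
\end{enumerate}

At the regular points in (R2), $u$ is $C^{1,\alpha}$ up to the boundary, and
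$|\nabla u|^2=c$ there because the blow-ups are minimizers. Since
$-\Delta u=\lambda u$ in $\{u>0\}$, the hodograph method \cite{KN} shows that the
hypersurface is smooth.

\begin{lemma}\label{lem:density}
If $x\in\p\{u>0\}\cap\p\{u<0\}$, then $|B_r(x)\setminus\Omega|=o(r^d)$.
\end{lemma}

\begin{proof}
By (R1), every sequence $r\to0$ has a subsequence along which
$u_r=u(x+r\,\cdot)/r$ converges locally uniformly to a Lipschitz function $u_0$.
This limit is harmonic where it is nonzero, and takes both signs in every ball
about the origin. Passing to the limit in
$\frac12\Delta(u_r^\pm)^2=|\nabla u_r^\pm|^2-r^2\lambda(u_r^\pm)^2$, we see that
$u_r^\pm\to u_0^\pm$ strongly in $H^1_{\rm loc}$.

The functions $e^{\sqrt\lambda\,t}u^\pm(y)$ are subharmonic in
$(y,t)\in\bbR^{d+1}$, and their product is zero. Their Alt--Caffarelli--Friedman
functional \cite{ACF} at $(x,0)$ is thus monotone in the radius. It follows that
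the functional of the pair $u_0^\pm$, viewed on $\bbR^{d+1}$, is a positive
constant. By the case of equality \cite[Theorem~2.9]{PSU}, we have
$u_0^\pm(y)=a_\pm(y\cdot e)^\pm$ for some unit vector $e$ and $a_\pm>0$. The zero
set of $u_0$ is a hyperplane, and so $|B_1\cap\{u_r=0\}|\to0$.
\end{proof}

\subsection{Minimizers without cusps}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
We obtain a contradiction by applying Proposition~\ref{prop:almost} to the bounded
open set
\[
  \Omega^*=\{x:|B_r(x)\setminus\Omega|=0\text{ for some }r>0\}.
\]
It contains the open set $\{u\neq0\}$, and agrees with $\Omega$ almost everywhere.

Let $x\in\p\Omega^*$. Then $x\notin\Omega^*$, so $u(x)=0$. As $x$ is not a cusp,
Lemma~\ref{lem:density} shows that $u$ has one sign, say $u\geq0$, in a ball $B$
about $x$. We claim that $\Omega^*\cap B=\{u>0\}\cap B$. Indeed, suppose that
$y\in\Omega^*\cap B$ and $u(y)=0$. Near $y$ the zero set of $u$ has measure zero,
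so it consists of singular points in the sense of (R2), and has zero capacity.
Hence $-\Delta u=\lambda u$ in a full neighborhood of $y$, which contradicts the
strong maximum principle. This proves the claim. It follows that $\Omega^*$ is
almost smooth, and that for small $\epsilon$ the function $u$ has no zeros in
$\{x\in\Omega^*:\dist(x,\p\Omega^*)<2\epsilon\}$.

By truncation and \eqref{eq:cutoff}, a function in $H^1(\bbR^d)$ that vanishes
almost everywhere outside $\Omega^*$ belongs to $H^1_0(\Omega^*)$. Therefore
$\lambda_i(\Omega^*)\leq\lambda_i(\Omega)$ for all $i$. Thus $\Omega^*$ is a
minimizer, with $\lambda_{k-1}(\Omega^*)<\lambda_k(\Omega^*)=\lambda$.

It remains to bound the gradient of the $(k-1)$st eigenfunction $\phi$ of
$\Omega^*$. Let $U=\{x\in\Omega^*:\dist(x,\p\Omega^*)<\epsilon\}$. By the
Faber--Krahn inequality we can take $\epsilon$ so small that
$\lambda_1(U)>\lambda$. Choose $M$ with $|\phi|<M|u|$ on the compact set
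$\Omega^*\cap\p U$. The functions $z=(\pm\phi-M|u|)^+$ belong to $H^1_0(U)$, and
satisfy $-\Delta z\leq\lambda z$ where they are positive. Hence
$\int_U|\nabla z|^2\leq\lambda\int_Uz^2$, and so $z=0$ in $U$. Since $u$ is
Lipschitz, we conclude that $|\phi|\leq C\dist(\cdot,\p\Omega^*)$. Interior
estimates then show that $\nabla\phi$ is bounded, and
Proposition~\ref{prop:almost} gives the contradiction.
\end{proof}

\subsection{Cutting along the nodal set}
The spectral flow in \cite{BCHS} gradually imposes a Dirichlet condition on the
nodal set, which preserves $u$ and raises the eigenvalues below it. We do the same
by removing pieces of the closed set $Z=\{u=0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
All inclusions below are up to sets of zero capacity. Enumerate the closed balls
with rational center and radius as $B^1,B^2,\ldots$, and let $\omega_0=\Omega$. Put
$\omega_n=\omega_{n-1}\setminus(Z\cap B^n)$ if the $k$th eigenvalue of this set is
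$\lambda$, and $\omega_n=\omega_{n-1}$ otherwise. Then
$\bigcap_nH^1_0(\omega_n)=H^1_0(\omega)$, where $\omega$ is the quasi-open set
$\bigcup_i\{v_i\neq0\}$ and $(v_i)$ is a dense sequence in the intersection.

Since $u\in H^1_0(\omega)$, Lemma~\ref{lem:almostmin} gives
$|\Omega\setminus\omega|=0$. Along a subsequence, the first $k$ eigenfunctions of
$\omega_n$ converge weakly in $H^1$, and strongly in $L^2$, to elements of
$H^1_0(\omega)$. Hence $\lambda_k(\omega)=\lambda$, and $\omega$ is a minimizer.

Suppose that $\lambda_{k-1}(\omega)<\lambda$. By \eqref{eq:log}, we have
$\lambda_{k-1}(\omega\setminus B^n)<\lambda$ whenever the radius of $B^n$ is below
some fixed positive number. For such $n$, the set
$\omega_{n-1}\setminus(Z\cap B^n)$ has $k-1$ eigenvalues below $\lambda$, and has
$u$ as an eigenfunction. Its $k$th eigenvalue is thus $\lambda$, so $Z\cap B^n$ was
removed at step $n$. These balls cover $\bbR^d$, and hence $\omega=\{u\neq0\}$. But
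$|u|$ is a positive eigenfunction on this set, so $\lambda_1(\omega)=\lambda$. This
contradicts $\lambda_{k-1}(\omega)<\lambda$.
\end{proof}

\section{The radial eigenfunctions of the disk revisited}\label{sec:disk}

We finish with the example treated in \cite{Ber}. Let $\Omega$ be the unit disk and
$\lambda=j^2$, where $J_0(j)=0$. This eigenvalue is simple, and its eigenfunction
satisfies \eqref{eq:first}. The space $S$ consists of the functions with mean zero,
and $\DN$ multiplies $\cos n\theta$ and $\sin n\theta$ by
$\sigma_n=jJ_n'(j)/J_n(j)$. The Bessel recurrence relations give
\[
  \sigma_1=-1,\qquad \sigma_2=\frac{j^2-4}2,\qquad
  \sigma_3+1=\frac{4(j^2-4)}{8-j^2}.
\]
Since $H=1$, the first modes lie in the kernel of $\DN+H$; they correspond to
translations. For $f=\cos2\theta$ we have
\[
  \ip{\DN f}{Af}=\frac\pi2(j^2-4)(8-j^2).
\]
This is positive for the ground state, where $j^2\approx5.78$, and negative for
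every other zero of $J_0$. In the latter case the conclusion of
Lemma~\ref{lem:anti} fails, so a partial derivative of $v^f$ is an unstable
direction. Its trace combines the modes $n=1$ and $n=3$, and indeed $\sigma_3+1<0$.
The threshold $j^2=8$ is exactly the condition $\lambda L^2=32\pi^2$ that appeared,
for a general domain, in \eqref{eq:length}.

\end{document}
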